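\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Spectral convergence of finite coverings\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold with virtually special
fundamental group and let $I$ be a compact set which misses the
spectrum of the universal covering $\tilde M$. We construct finite
coverings $M_i$ of $M$ which converge to $\tilde M$ and have at most
$(\log \vol\, M_i)^C$ eigenvalues in $I$. Up to the value of $C$, this
bound cannot be improved in general. It follows that in every
dimension $n$ there are arbitrarily large closed hyperbolic manifolds
with only polylogarithmically many eigenvalues below
$(n-1)^2/4-\epsilon$. Their waists and systoles in all dimensions
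bigger than $(n+1)/2$ are almost linear in the volume.
\end{abstract}

\section{Introduction}

This paper is about the Laplace spectra of closed manifolds which
converge to a non-compact limit. We ask how many eigenvalues have to
stay away from the spectrum of the limit. For a large class of limits,
which includes hyperbolic space of any dimension, we show that their
number can be reduced to a power of the logarithm of the volume.

Let $M$ be a closed connected Riemannian manifold, with universal
covering $\tilde M$, and let $\sigma(\tilde M)\subset[0,\infty)$ be
the $L^2$-spectrum of the Laplacian of $\tilde M$. Eigenvalues are
always counted with multiplicity.

\bigskip

{\bf Definition:} Connected finite coverings $M_i$ of $M$
\emph{converge to} $\tilde M$ if there are numbers $R_i\to\infty$ such
that the projection $\tilde M\to M_i$ is injective on every ball of
radius $R_i$.

\bigskip

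This is a special case of Lipschitz convergence of pointed manifolds.
Extending work of Colbois and Courtois [CC], Fissmer and Hamenst\"adt
[FH] proved that under Lipschitz convergence the spectra converge
below a threshold. The threshold is given by the Rayleigh quotients of
those parts of $M_i$ which disappear in the limit. For coverings this
criterion gives nothing. If $\pi_1(M)$ is not amenable then
$0\notin\sigma(\tilde M)$ [Br], and so the threshold vanishes. What
remains true in general is that every point of $\sigma(\tilde M)$ is a
limit of eigenvalues of $M_i$, and that a compact set disjoint from
$\sigma(\tilde M)$ contains $o(\vol\,M_i)$ of them.

For graphs [BC] and for hyperbolic surfaces [HM], [LM] the coverings
can be chosen so that this number stays bounded. The proofs use
permutation representations of free groups which converge strongly to
the regular representation. The natural class of groups for the same
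question in higher dimensions is the following.

\bigskip

{\bf Definition:} A group is \emph{virtually special} if it has a
subgroup of finite index which embeds into a finitely generated
right-angled Coxeter group.

\bigskip

The class is closed under direct products. It contains the fundamental
groups of all closed hyperbolic manifolds of dimension $2$ or $3$ [A].
It also contains those of all closed standard arithmetic hyperbolic
manifolds [BHW], which exist in every dimension. Magee and Thomas [MT]
showed that virtually special groups have strongly convergent
{\sl unitary} representations, and by [GKMP] these can be taken to
have finite image. This controls the spectra of certain flat bundles
over $M$, but it does not control the spectra of coverings. Our main
result does.

\bigskip

{\bf Theorem A:} {\it Let $M$ be a closed connected Riemannian
manifold whose fundamental group is virtually special and not
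amenable. Let $I\subset[0,\infty)$ be a compact set disjoint from
$\sigma(\tilde M)$. Then there are a number $C>0$ and finite coverings
$M_i$ of $M$ which converge to $\tilde M$ and have at most
$(\log\vol\,M_i)^C$ eigenvalues in $I$. The same statement holds for
the Hodge Laplacian on forms of any degree.}

\bigskip

We exclude amenable groups only because for them every finite covering
has its spectrum in $\sigma(\tilde M)$. A version for eigenvalues
below the essential spectrum of a non-compact manifold is given in
Corollary 2.6.

The logarithm in Theorem A cannot be avoided. A product of three
hyperbolic planes has spectrum $[3/4,\infty)$, and in Section 3 we
prove the following lower bound.

\bigskip

{\bf Theorem B:} {\it Let $M$ be a product of three closed hyperbolic
surfaces. There is a number $c>0$ such that every connected finite
covering $M'$ of $M$ has at least $c(\log\vol\,M')^{1/2}$ eigenvalues
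in $[0,2/3]$.}

\bigskip

This is a quantitative form of the observation, see [Ma], that a
product of three free groups has no strongly convergent permutation
representations.

Section 4 deals with closed hyperbolic $n$-manifolds. Here
$\sigma(\tilde M)=[(n-1)^2/4,\infty)$. For $n=3$ Magee and Thomas [MT]
conjectured that the results for surfaces continue to hold; see [HPRT]
for a first step. For $n\geq4$ not even the congruence coverings of
standard arithmetic manifolds have the expected spectral gap, since
they have eigenvalues arbitrarily close to $n-2<(n-1)^2/4$ [BLS]. To
our knowledge, the best upper bounds available in these dimensions for
the number of eigenvalues below $(n-1)^2/4-\epsilon$, with $\epsilon$
small, were powers of the volume, of the kind introduced by Sarnak and
Xue [SX].

\bigskip

{\bf Theorem C:} {\it Let $M$ be a closed hyperbolic manifold of
dimension $n\geq2$ with virtually special fundamental group. There is
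a number $C>0$ such that for every $\epsilon\in(0,1/16]$ there are
finite coverings $M_i$ of $M$, of volume $V_i$, which converge to
$\mathbb{H}^n$ and have the following properties.
\begin{enumerate}
\item At most $(\log V_i)^{C/\epsilon}$ eigenvalues of $M_i$ lie in
$[0,(n-1)^2/4-\epsilon]$.
\item Every nonzero stationary integral varifold in $M_i$ of dimension
$q>(n+1)/2$ has mass at least $V_i/(\log V_i)^{C/\epsilon}$.
\end{enumerate}}

\bigskip

The constant $(n-1)^2/4$ is optimal, because the number of eigenvalues
below any larger constant is comparable to $V_i$. The second property
applies to closed minimal submanifolds and to mass minimizing cycles.
It therefore bounds the $q$-systoles of $M_i$ with coefficients in
$\mathbb{Z}$ or $\mathbb{Z}/2$. It also bounds the $q$-waist, that is,
the min-max mass of sweepouts of $M_i$ by $q$-cycles: by a theorem of
Almgren this number is the mass of a nonzero stationary integral
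varifold [P]. Thus up to a polylogarithmic factor, real hyperbolic
manifolds can be expanders in every codimension smaller than
$(n-1)/2$.

We do not remove the exceptional eigenvalues in Theorem C. In
particular, we do not decide whether for $n\geq4$ the {\sl first}
positive eigenvalue of large closed hyperbolic $n$-manifolds can tend
to $(n-1)^2/4$.

Our manifolds $M_i$ are random abelian coverings of much smaller
manifolds. As in Millson's work [Mi], the coverings are defined by
cohomology classes dual to walls. For regular graphs, abelian lifts of
very large degree were studied in [ACKM], and a nearly optimal bound
for their new eigenvalues was proved in [JMOPT]. In higher dimensions
a random sign has to be attached to a whole wall instead of a single
edge, and walls are large and cross each other. The new ingredient is
Proposition 2.3. It is an inequality of Haagerup type for such signs
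which holds for very high moments.

\section{Proof of Theorem A}

Let $W$ be a right-angled Coxeter group with standard generators
$s_1,\dots,s_d$ and word norm $\vert\cdot\vert$. We begin with some
standard facts, for which we refer to [D] and [S].

The Cayley graph of $W$ is the $1$-skeleton of a CAT(0) cube complex.
Its hyperplanes are called {\sl walls}, and we identify them with the
conjugates of the generators. The edge from $w$ to $ws_j$ crosses the
wall $ws_jw^{-1}$, which is said to have {\sl type} $j$. The group $W$
acts on the walls by conjugation, and distinct walls of the same type
are disjoint.

Let $T(w)$ be the set of the $\vert w\vert$ walls which separate $1$
from $w$. If $w=s_{j_1}\cdots s_{j_\ell}$ is a reduced word, these are
the elements $s_{j_1}\cdots s_{j_i}\cdots s_{j_1}$ for
$1\leq i\leq\ell$, and their word norms are smaller than
$2\vert w\vert$. The walls separating $u$ from $w$ form the symmetric
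difference of $T(u)$ and $T(w)$. In particular, $T(w)$ determines $w$.

For a wall $t$ let $D(t)$ consist of $t$ and of all walls which
separate $t$ from $1$. Writing $t'\leq t$ for $t'\in D(t)$ defines a
partial order with the following properties.
\begin{enumerate}
\item[(a)] Disjoint walls in $T(w)$ are comparable. Hence the walls of
a given type in $T(w)$ form a chain.
\item[(b)] $T(w)$ is a lower set, and every lower set contained in
$T(w)$ equals $T(u)$ for some $u\in W$.
\item[(c)] If $t\in T(w)$ then
$\{t'\in T(w)\mid t'\geq t\}=wD(w^{-1}tw)w^{-1}$. Both sides consist
of $t$ and the walls which separate $t$ from $w$.
\end{enumerate}

Fix integers $R\geq r\geq1$. The {\sl profile} of $w$ is the $d$-tuple
of the lengths of the chains in (a). In each of these chains we call
the walls at the positions $r,2r,3r,\dots$ {\sl marked}. We list the
marked walls as $t_1(w),\dots,t_m(w)$, ordered first by type and then
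by position. Their number $m\leq\vert w\vert/r$ depends only on the
profile.

The first lemma says that if each marked wall is known as seen from
one of the two ends of $w$, then little of $w$ remains unknown.
Splitting sets of walls in this way is familiar from the proof of
rapid decay for cube complexes [CR].

\bigskip

{\bf Lemma 2.1:} {\it Let $B$ be the set of all elements of $W$ with a
given profile, and assume that their word norm is at most $R$. Let
$S\subset\{1,\dots,m\}$. Then $B$ can be divided into at most
$(R+1)^d(d+1)^{dr}$ classes with the following property. On each class
there is a factorization $w=u(w)v(w)$ such that $u(w)$ is a function
of the tuple $(t_i(w))_{i\in S}$ and $v(w)$ is a function of the tuple
$(w^{-1}t_i(w)w)_{i\notin S}$.}

{\it Proof:} For $w\in B$ put
\[L=\bigcup_{i\in S}D(t_i(w)),\qquad
U=\bigcup_{i\notin S}\{t\in T(w)\mid t\geq t_i(w)\}.\]
The sets $L-U\subset T(w)-U$ are lower sets. By (b) they equal $T(u)$
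and $T(u')$ for some $u,u'\in W$. Put $h=u^{-1}u'$. Then
$\vert h\vert$ is the cardinality of $T(w)-(L\cup U)$. This set meets
each of the $d$ chains in an interval without marked walls, and so
$\vert h\vert\leq dr$.

Define the class of $w$ to be the pair which consists of the profile
of $u$ and the element $h$. There are at most $(R+1)^d(d+1)^{dr}$ such
pairs. Fix one of them.

If $(a_1,\dots,a_d)$ is the profile of $u$, then $T(u)$ consists of
the $a_j$ smallest walls of type $j$ in $L$, for $j=1,\dots,d$. Thus
$u(w)=u$ is determined by $L$, and hence by $(t_i(w))_{i\in S}$. The
set $U$ consists of the walls which separate $u'$ from $w$. By (c),
\[T(w^{-1}u')=w^{-1}Uw=\bigcup_{i\notin S}D(w^{-1}t_i(w)w).\]
So the second tuple determines $w^{-1}u'$, and with it the element
$v(w)=u^{-1}w=h(w^{-1}u')^{-1}$. {\bf q.e.d.}

\bigskip

{\bf Lemma 2.2:} {\it There is a number $c_0=c_0(d)$ such that for
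every integer $R\geq1$ the group $W$ has a finite quotient $G$ of
order at most $e^{c_0R}$ into which the ball of radius $2R$ injects.}

{\it Proof:} The Tits representation $W\to GL_d(\mathbb{Z})$ is
faithful [D]. It is given by $s_je_j=-e_j$, and for $i\neq j$ by
$s_je_i=e_i$ if $s_i$ and $s_j$ commute and $s_je_i=e_i+2e_j$
otherwise. The entries of the matrix of $w$ are therefore at most
$3^{\vert w\vert}$ in absolute value. Let $G$ be the image of $W$
modulo $3^{2R+1}$. {\bf q.e.d.}

\bigskip

We use the same letter for an element of $W$ and for its image in $G$.
For a function $\theta:G\to\{\pm1\}$ and $f\in\ell^2(G)$ define
\[(\pi_\theta(s_j)f)(x)=\theta(xs_jx^{-1})f(xs_j).\]
The element $xs_jx^{-1}$ does not change if $x$ is multiplied on the
right by a generator which commutes with $s_j$, including $s_j$
itself. Hence these operators satisfy the relations of $W$ and define
a unitary representation. If $E_{x,y}$ are the matrix units of
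$\ell^2(G)$, then
\begin{equation}\label{rep}
\pi_\theta(w)=\sum_{x\in G}\Bigl(\prod_{t\in T(w)}
\theta(xtx^{-1})\Bigr)E_{x,xw}.
\end{equation}

Write $\Vert A\Vert$ for the operator norm of a matrix $A$, and for an
integer $k\geq1$ put $\Vert A\Vert_{2k}=({\rm tr}(A^*A)^k)^{1/2k}$.
Then $\Vert A\Vert\leq\Vert A\Vert_{2k}\leq\Vert A\Vert_2$. We need
the non-commutative Khintchine inequality, with the constant of
Buchholz [Bu]. For matrices $A_g$ of equal size and independent
uniformly distributed signs $\theta_g$ it gives
\begin{equation}\label{nck}
\E\Bigl\Vert\sum_g\theta_gA_g\Bigr\Vert_{2k}^{2k}\leq
(2k)^k\Bigl({\rm tr}\bigl(\sum_gA_gA_g^*\bigr)^k+
{\rm tr}\bigl(\sum_gA_g^*A_g\bigr)^k\Bigr).
\end{equation}
The two traces are the values of $\Vert\cdot\Vert_{2k}^{2k}$ on the
block row and on the block column formed by the matrices $A_g$. So the
inequality can be iterated, an idea which goes back to Haagerup and
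Pisier [HP]; see also [BLNH]. Each iteration costs a factor of order
$\sqrt k$ in the norm. For this reason we only use the signs of the
marked walls.

For $z=\sum a_ww\in\mathbb{C}[W]$ let
$\vert z\vert_2=(\sum\vert a_w\vert^2)^{1/2}$.

\bigskip

{\bf Proposition 2.3:} {\it Let the signs $\theta(g)$, $g\in G$, be
independent and uniformly distributed. If $z\in\mathbb{C}[W]$ is
supported in the ball of radius $R$, then for all integers $k\geq1$
and $1\leq r\leq R$ we have
\[\bigl(\E\Vert\pi_\theta(z)\Vert_{2k}^{2k}\bigr)^{1/2k}\leq
(R+1)^{2d}(d+1)^{dr}(4eR\sqrt k)^{R/r}\,\vert G\vert^{1/2k}\,
\vert z\vert_2.\]}

{\it Proof:} The left hand side is a seminorm in $z$, and at most
$(R+1)^d$ profiles occur in the ball of radius $R$. So we may assume
that $z=\sum_{w\in B}a_ww$ with $B$ as in Lemma 2.1, and prove the
estimate with $(R+1)^d$ in place of $(R+1)^{2d}$. Let $\ell\leq R$ be
the word norm of the elements of $B$, and let $m\leq R/r$ be their
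number of marked walls.

\smallskip
\noindent{\sl Step 1:}

We first make the marked signs independent of the others. Choose a
random coloring $\kappa:G\to\{0,\dots,m\}$, independent of $\theta$,
whose values are independent and equal to each of $1,\dots,m$ with
probability $1/(2R)$. Call a pair $(x,w)\in G\times B$ {\sl adapted}
if $xt_i(w)x^{-1}$ has color $i$ for every $i$, and if $xtx^{-1}$ has
color $0$ for every unmarked wall $t\in T(w)$.

By Lemma 2.2 the $\ell$ elements $xtx^{-1}\in G$ with $t\in T(w)$ are
distinct. Hence every pair is adapted with the same probability
\[\alpha=(2R)^{-m}\Bigl(1-\frac{m}{2R}\Bigr)^{\ell-m}\geq(2eR)^{-m}.\]
Here we used that $1-y\geq e^{-2y}$ for $0\leq y\leq1/2$.

Expand $\pi_\theta(z)$ by means of (\ref{rep}), and let $Z$ be the sum
of the terms which belong to adapted pairs. The average of $Z$ over
$\kappa$ equals $\alpha\pi_\theta(z)$. By Minkowski's inequality it is
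enough to show that
\begin{equation}\label{goal}
\bigl(\E\Vert Z\Vert_{2k}^{2k}\bigr)^{1/2k}\leq
(R+1)^d(d+1)^{dr}(2\sqrt k)^m\,\vert G\vert^{1/2k}\,\vert z\vert_2
\end{equation}
whenever $\kappa$ and the signs on $\kappa^{-1}(0)$ are fixed.

\smallskip
\noindent{\sl Step 2:}

With these data fixed we have
\[Z=\sum_g\theta(g_1)\cdots\theta(g_m)A_g,\]
where $g=(g_1,\dots,g_m)$ runs through
$\kappa^{-1}(1)\times\dots\times\kappa^{-1}(m)$. The matrix $A_g$ is
not random. It is a sum of terms $\pm a_wE_{x,xw}$, one for each
adapted pair such that $xt_i(w)x^{-1}=g_i$ for all $i$.

For $S\subset\{1,\dots,m\}$ define a matrix $A^S$ as follows. Its rows
are indexed by the tuples $(x,(g_i)_{i\in S})$, its columns are
indexed by the tuples $(y,(g_i)_{i\notin S})$, and the corresponding
entry is $A_g(x,y)$. The $m$ families of signs in $Z$ are independent.
We apply (\ref{nck}) to one family after the other and obtain
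\[\E\Vert Z\Vert_{2k}^{2k}\leq(2k)^{km}\sum_S\Vert A^S\Vert_{2k}^{2k}
\leq(2\sqrt k)^{2km}\max_S\Vert A^S\Vert_{2k}^{2k}.\]

\smallskip
\noindent{\sl Step 3:}

Fix $S$ and one of the classes given by Lemma 2.1. Let $A$ be the part
of $A^S$ which comes from the elements $w$ of this class. To prove
(\ref{goal}) it remains to show that
$\Vert A\Vert_{2k}\leq\vert G\vert^{1/2k}\vert z\vert_2$.

An adapted pair $(x,w)$, with $y=xw$, contributes $\pm a_w$ to the
entry of $A$ whose row and column are
\[\bigl(x,\ (x\,t_i(w)\,x^{-1})_{i\in S}\bigr)\quad{\rm and}\quad
\bigl(y,\ (y\,(w^{-1}t_i(w)w)\,y^{-1})_{i\notin S}\bigr).\]
Distinct pairs contribute to distinct entries, because $x^{-1}y\in G$
determines $w$. The walls $t_i(w)\in T(w)$ and
$w^{-1}t_i(w)w\in T(w^{-1})$ have word norm smaller than $2R$, so they
too are determined by their images in $G$. By Lemma 2.1, the row
determines $u(w)$ and the column determines $v(w)$. Consequently the
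element
\[xu(w)=yv(w)^{-1}\in G\]
can be read off from the row alone, and also from the column alone.

This means that after permuting rows and columns, $A$ is a direct sum
of blocks indexed by $G$. In the block with index $g$ each $w$ occurs
at most once, since we must have $x=gu(w)^{-1}$. The Hilbert-Schmidt
norm of every block is therefore at most $\vert z\vert_2$, and
$\Vert A\Vert_{2k}^{2k}\leq\vert G\vert\,\vert z\vert_2^{2k}$.
{\bf q.e.d.}

\bigskip

A bound for the moment of order $2k$ allows us to treat $2^k$ choices
of signs at once. Fix $\eta\in(0,1]$ and put
\[k=\lceil e^{\eta^2R}\rceil,\qquad Q=(\mathbb{Z}/2)^k.\]
Choose a uniformly distributed random map $\xi:G\to Q$. For the same
reason as before, the formula
\[(x,a)s_j=(xs_j,\ a+\xi(xs_jx^{-1}))\]
defines a right action of $W$ on $X=G\times Q$. Let
${\cal H}\subset\ell^2(X)$ be the orthogonal complement of the
functions which depend only on the first coordinate, and let $\pi$ be
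the representation of $W$ on ${\cal H}$.

\bigskip

{\bf Corollary 2.4:} {\it Put $c_1=1+d\log(d+1)$. If $R$ is
sufficiently large in terms of $d$ and $\eta$, then every
$z\in\mathbb{C}[W]$ which is supported in the ball of radius $R$
satisfies
\[\E\Vert\pi(z)\Vert^2\leq2e^{2c_1\eta R}\vert z\vert_2^2.\]}

{\it Proof:} By Fourier expansion on $Q$, the representation $\pi$ is
the direct sum of the representations $\pi_{\chi\circ\xi}$, where
$\chi$ runs through the nontrivial characters of $Q$. For each such
$\chi$ the signs $\chi(\xi(g))$ are independent and uniformly
distributed.

We use Proposition 2.3 with $r=\lceil\eta R\rceil$. Then
\[(4eR\sqrt k)^{R/r}\leq(8eR)^{1/\eta}e^{\eta R/2},\qquad
(d+1)^{dr}\leq(d+1)^de^{(c_1-1)\eta R},\]
and $\vert G\vert^{1/2k}\to1$ as $R\to\infty$. For large $R$ the bound
in the proposition is thus at most $e^{c_1\eta R}\vert z\vert_2$.
Summing over $\chi$ gives
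$\E\Vert\pi(z)\Vert^{2k}\leq2^k(e^{c_1\eta R}\vert z\vert_2)^{2k}$,
and the claim follows from Jensen's inequality. {\bf q.e.d.}

\bigskip

{\bf Remark:} Let $z$ be supported in the ball of radius $\ell\geq1$
and let $\Vert z\Vert_{\rm reg}$ be its norm in the regular
representation. Apply the corollary to $(z^*z)^j$ with
$j=\lfloor R/(2\ell)\rfloor$. It shows that
$\Vert\pi(z)\Vert\leq e^{2c_1\eta\ell}\Vert z\Vert_{\rm reg}$ with
probability tending to one. Letting $\eta$ tend slowly to zero we
recover the theorem of [MT], with signed permutation matrices.

\bigskip

Now let $M$ be a closed Riemannian manifold whose fundamental group
$\Gamma$ is a subgroup of $W$. The $\Gamma$-sets $X$ and $G$ define
possibly disconnected coverings
\[M(X)=X\times_\Gamma\tilde M\ \to\ M(G)=G\times_\Gamma\tilde M\ \to\
M.\]
The first of these maps has degree $2^k$. Call a differential form on
$M(X)$ {\sl new} if it is orthogonal to all forms lifted from $M(G)$.
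The Laplacian preserves the space of new forms, and we call its
eigenvalues on this space the {\sl new eigenvalues}.

Let ${\cal F}\subset\tilde M$ be a bounded measurable fundamental
domain for $\Gamma$. Choose $b\geq1$ such that
$\vert\gamma\vert\leq b\max\{1,\dist(x,\gamma y)\}$ for all
$\gamma\in\Gamma$ and $x,y\in{\cal F}$.

\bigskip

{\bf Lemma 2.5:} {\it Let $R\geq b$ be as in Corollary 2.4. Let $P$ be
a $\Gamma$-invariant integral operator on $p$-forms on $\tilde M$
whose kernel is bounded and vanishes for $\dist(x,y)>R/b$. Then the
operator $P^{\rm new}$ which $P$ induces on the new forms satisfies
\[\E\Vert P^{\rm new}\Vert^2\leq2e^{2c_1\eta R}
\int_{\cal F}\int_{\tilde M}\vert P(x,y)\vert^2dy\,dx.\]}

{\it Proof:} Let first $p=0$. New functions correspond to maps
$F:\tilde M\to{\cal H}$ with $F(\gamma y)=\pi(\gamma)F(y)$, and hence
to elements of $L^2({\cal F},{\cal H})$. In these terms
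\[P^{\rm new}F(x)=\int_{\cal F}\pi(z_{x,y})F(y)\,dy,\qquad
z_{x,y}=\sum_{\gamma\in\Gamma}P(x,\gamma y)\gamma.\]
The Cauchy-Schwarz inequality gives
$\Vert P^{\rm new}\Vert^2\leq\int_{\cal F}\int_{\cal F}
\Vert\pi(z_{x,y})\Vert^2dy\,dx$. Each $z_{x,y}$ is supported in the
ball of radius $R$, so Corollary 2.4 applies under the integral.

For $p>0$ we choose a measurable orthonormal frame for the $p$-forms
on $M$. Then $P$ is a matrix of scalar kernels, and we add up the
estimates for its entries. In this case $\vert P(x,y)\vert$ is the
Hilbert-Schmidt norm. {\bf q.e.d.}

\bigskip

{\it Proof of Theorem A:} After passing to a finite covering of $M$ we
may assume that $\Gamma\subset W$. Let $\Delta$ be the Laplacian on
$p$-forms, and let $I$ be a compact set which misses its spectrum on
$\tilde M$.

The even real Schwartz functions with compactly supported Fourier
transform are uniformly dense among the even real continuous functions
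which vanish at infinity. So there is such a function $\varphi$ with
$\varphi(\sqrt\lambda)\geq1$ for $\lambda\in I$, and with
$\vert\varphi(\sqrt\lambda)\vert\leq1/2$ on the spectrum of
$\tilde M$. By finite propagation speed [CGT], the operator
$P=\varphi(\sqrt\Delta)$ on $\tilde M$ has a bounded kernel which
vanishes beyond some distance $\tau_0>0$, and it induces the operator
$\varphi(\sqrt\Delta)$ on every finite covering of $M$.

Put $j=\lfloor R/(b\tau_0)\rfloor$. Lemma 2.5 applies to $P^j$. Since
$\Vert P\Vert\leq1/2$ on $\tilde M$, it gives
\[\E\Vert(P^{\rm new})^j\Vert^2\leq2e^{2c_1\eta R}\,4^{1-j}
\int_{\cal F}\int_{\tilde M}\vert P(x,y)\vert^2dy\,dx.\]
If $c_1\eta b\tau_0<\log2$, then the right hand side tends to $0$ as
$R\to\infty$. A new eigenvalue in $I$ forces
$\Vert(P^{\rm new})^j\Vert\geq1$. Hence with probability tending to
one there is no new eigenvalue in $I$.

Since $\Gamma$ is not amenable we have $0\notin\sigma(\tilde M)$ [Br],
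and the same argument applies to functions and the set $\{0\}$. Fix
$\eta$ small enough for both applications. For every large $R$ choose
$\xi$ such that both conclusions hold.

Let $N_R$ be a component of $M(G)$ and let $M_R$ be its preimage in
$M(X)$. As no nonzero locally constant function is new, $M_R$ is
connected. By Lemma 2.2 the normal subgroup $\pi_1(N_R)$ of $\Gamma$
has no nontrivial element of word norm at most $2R$. So both $N_R$ and
$M_R$ converge to $\tilde M$.

Every eigenform on $M_R$ with eigenvalue in $I$ is lifted from $N_R$.
The number of eigenvalues of $N_R$ in $I$ is at most the squared
Hilbert-Schmidt norm of $\varphi(\sqrt\Delta)$ on $N_R$. This is at
most $a\vert G\vert$ for a number $a$ which does not depend on $R$.
Finally, we have $\vert G\vert\leq k^{c_0/\eta^2}$ and
$\vol\,M_R\geq2^k\vol\,M$. Thus for every fixed $a>0$ and all large
$R$,
\begin{equation}\label{size}
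a\vert G\vert\leq(\log\vol\,M_R)^{2c_0/\eta^2}.
\end{equation}
This proves the theorem. {\bf q.e.d.}

\bigskip

For non-compact manifolds the eigenvalues below the essential spectrum
can be localized to a compact set by a cut-off, much as in [FH]. Write
${\cal R}(f)=\Vert\nabla f\Vert^2/\Vert f\Vert^2$ for the Rayleigh
quotient of a function $f$.

\bigskip

{\bf Corollary 2.6:} {\it Let $M$ be a complete connected non-compact
Riemannian manifold with virtually special fundamental group. Let
$\lambda\geq\min\sigma(M)$ be smaller than $\min\sigma(\tilde M)$ and
smaller than the bottom of the essential spectrum of $M$. Then there
are a number $C>0$ and connected coverings of $M$, of degree
$D_i\to\infty$, whose spectrum in $[0,\lambda]$ consists of at most
$(\log D_i)^C$ eigenvalues.}

{\it Proof:} Choose $\delta>0$ such that $\lambda+2\delta$ is still
smaller than both bounds. There is a compact set $K\subset M$ such
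that ${\cal R}(f)\geq\lambda+2\delta$ for all $f$ supported in $M-K$.
Taking the $\ell^2$-norm along the fibers of a covering does not
increase Rayleigh quotients. So the same estimate holds over $M-K$ in
every finite covering, and we may assume that $\Gamma\subset W$.

Choose smooth functions $u_1,u_2$ on $M$ with $u_1^2+u_2^2=1$ and
$\vert\nabla u_1\vert^2+\vert\nabla u_2\vert^2\leq\delta$, such that
$u_2$ vanishes near $K$ and $u_1$ is supported in a relatively compact
domain $\Omega$ with smooth boundary. On every finite covering we have
\[\Vert\nabla f\Vert^2\geq\Vert\nabla(u_1f)\Vert^2+
(\lambda+2\delta)\Vert u_2f\Vert^2-\delta\Vert f\Vert^2.\]
Hence if ${\cal R}(f)\leq\lambda$, then $u_1f\neq0$ and
${\cal R}(u_1f)\leq\lambda+\delta$. Moreover, if $f$ is new then so is
$u_1f$.

The estimates in Lemma 2.5 and in the proof of Theorem A only use
compactness of the base and finite propagation speed. They apply to
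the Dirichlet Laplacian over $\Omega$ and the set
$I=[0,\lambda+\delta]$, because the Dirichlet spectrum of the preimage
of $\Omega$ in $\tilde M$ is bounded from below by
$\min\sigma(\tilde M)$. We conclude that for suitable $\xi$ the
manifold $M(X)$ has no new spectrum in $[0,\lambda]$, and that the
spectral subspace of $N_R$ for $[0,\lambda]$ has dimension at most
$a\vert G\vert$. If $M_R$ were disconnected then the new spectrum
would contain $\sigma(M)$, which meets $[0,\lambda]$. So $M_R$ is
connected, and (\ref{size}) finishes the proof. {\bf q.e.d.}

\section{Products of surfaces}

In this section we prove Theorem B. A covering with few small
eigenvalues turns out to be close to an abelian covering, and this
restricts the growth of its balls.

Let $\Gamma=\Gamma_1\times\Gamma_2\times\Gamma_3$ be a product of
finitely generated groups. We fix a finite generating set for each
factor and use their union for $\Gamma$.

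\bigskip

{\bf Lemma 3.1:} {\it For every $\delta>0$ there is a number $C>0$
with the following property. Let $X$ be a finite right $\Gamma$-set on
which each $\Gamma_i$ has at most $h$ orbits. Then for $x\in X$ and
$\tau\geq0$, the set $\{x\gamma\mid\vert\gamma\vert\leq\tau\}$ has at
most $\exp(\delta\tau+Ch^2)$ elements.}

{\it Proof:} It is enough to prove such a bound for $\gamma$ in a
single factor, say in $\Gamma_1$. Put $O_i=x\Gamma_i$ and
$Y=O_1\cap O_2\cap O_3$. Each factor permutes the orbits of the other
two. Let $\Gamma_i'\subset\Gamma_i$ be the subgroup which preserves
each of $O_1,O_2,O_3$. It has index at most $h^2$ and it preserves
$Y$.

If $\gamma\in\Gamma_i$ and $x\gamma\in Y$, then
$O_j\gamma=x\gamma\Gamma_j=O_j$ for all $j$. So $\Gamma_i'$ is
transitive on $Y$, and we obtain three transitive permutation groups
$A_1,A_2,A_3$ of $Y$ which commute with each other. The centralizer of
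the transitive group $A_3$ acts freely on $Y$. It contains the
transitive groups $A_1$ and $A_2$ and therefore equals both of them.
Hence $A_1$ is abelian.

The Schreier graph of $\Gamma_1'$ in $\Gamma_1$ has $E\leq C'h^2$
edges, where $C'$ is the number of generators. A word of length at
most $\tau$ defines a path in this graph which starts at the trivial
coset, and hence a $1$-chain $v\in\mathbb{Z}^E$ with
$\Vert v\Vert_1\leq\tau$. If two words $\gamma,\gamma'$ define the
same chain, then $\gamma'\gamma^{-1}$ is a null-homologous loop. It
lies in the commutator subgroup of $\Gamma_1'$, which fixes $x$, and
so $x\gamma=x\gamma'$. The number of chains is at most
\[e^{\delta\tau}\sum_{v\in\mathbb{Z}^E}e^{-\delta\Vert v\Vert_1}
=e^{\delta\tau}\coth(\delta/2)^E.\]
This is a bound of the required form. {\bf q.e.d.}

\bigskip

{\it Proof of Theorem B:} Write $M=S_1\times S_2\times S_3$ and
$\Gamma_i=\pi_1(S_i)$. Let $X$ be the fiber of $M'\to M$, and let
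$\nu\geq1$ be the number of eigenvalues of $M'$ in $[0,2/3]$. The
constants $C_1,C_2,\dots$ below depend only on $M$.

The set of $\Gamma_1$-orbits in $X$ defines a covering $M''$ of
$S_2\times S_3$. Since $M'$ covers $S_1\times M''$, the manifold $M''$
has at most $\nu$ eigenvalues in $[0,2/3]$. The spectrum of
$\mathbb{H}^2\times\mathbb{H}^2$ starts at $1/2$. So there is a radius
$\tau_0$ such that every ball of this radius supports a function with
Rayleigh quotient smaller than $2/3$. Taking $\ell^2$-norms along
fibers, we see that the same is true in $M''$. Hence $M''$ contains at
most $\nu$ disjoint balls of radius $\tau_0$, and it is covered by
$\nu$ balls of radius $2\tau_0$. This shows that $\Gamma_1$ has at
most $C_1\nu$ orbits in $X$. The same holds for $\Gamma_2$ and
$\Gamma_3$.

By Lemma 3.1, every ball in $M'$ satisfies
\begin{equation}\label{growth}
\vol\,B(y,\tau)\leq\exp(\tau/4+C_2\nu^2).
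\end{equation}
The volume of $B(y,1)$ is bounded from below in terms of $M$, and
$\log(3/2)>1/4$. So for every $y\in M'$ there is an integer
$\tau\geq1$ with $\tau+1\leq C_3\nu^2$ and
\[\vol\,B(y,\tau+1)\leq\tfrac32\vol\,B(y,\tau).\]
The function which equals $1$ on $B(y,\tau)$ and decreases linearly to
$0$ at distance $\tau+1$ from $y$ has Rayleigh quotient at most $1/2$.

It follows that $M'$ contains at most $\nu$ disjoint balls of radius
$C_3\nu^2$, and it is covered by $\nu$ balls of twice this radius. By
(\ref{growth}) we get $\vol\,M'\leq\nu\exp(C_4\nu^2)$, which is the
assertion. {\bf q.e.d.}

\section{Hyperbolic manifolds with few small eigenvalues}

We now specialize to hyperbolic $n$-manifolds and put $\rho=(n-1)/2$.
Let $P_\tau$ be the operator on $\mathbb{H}^n$ which integrates a
function over balls of radius $\tau$.

The mean of an eigenfunction with eigenvalue $\rho^2-s^2$ over a
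sphere of radius $\tau$ is $\phi_s(\tau)$ times its value at the
center, where
\[\phi_s(\tau)=\int_{S^{n-1}}(\cosh\tau-u_1\sinh\tau)^{-\rho-s}du\]
and $du$ is the invariant probability measure [H]. This function is
even and convex in the real variable $s$, and for imaginary $s$ we
have $\vert\phi_s\vert\leq\phi_0$. For fixed $s>0$ it is comparable to
$e^{(s-\rho)\tau}$. Thus $P_\tau$ multiplies an eigenfunction with
eigenvalue $\lambda\geq0$ by a number $h_\tau(\lambda)$, and for
$\epsilon\in(0,1/16]$ and $\tau\geq1$ we have
\begin{align}
h_\tau(\lambda)&\geq\beta^{-1}e^{(\rho+\sqrt\epsilon)\tau}
&&\text{if }\lambda\leq\rho^2-\epsilon,\label{low}\\
\vert h_\tau(\lambda)\vert&\leq\beta e^{(\rho+\sqrt\epsilon)\tau}
&&\text{if }\lambda\geq\rho^2-\epsilon.\label{up}
\end{align}
Here $\beta$ depends only on $n$ and $\epsilon$.

The next proposition compares (\ref{up}) with the volume growth of
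minimal submanifolds. Fr\k{a}czyk and Lowe [FL] used such a comparison
to bound waists of octonionic hyperbolic manifolds, where the spectral
gap comes from the representation theory of the isometry group.

\bigskip

{\bf Proposition 4.1:} {\it Let $M'\to N$ be a covering of degree $D$
between closed hyperbolic $n$-manifolds of injectivity radius bigger
than $1$. Assume that every eigenfunction on $M'$ with eigenvalue
smaller than $\rho^2-1/16$ is lifted from $N$. Then every nonzero
stationary integral varifold in $M'$ of dimension $q>(n+1)/2$ has mass
at least $cD$, where $c>0$ depends only on $n$.}

{\it Proof:} We write $c,C$ for positive constants which depend only
on $n$ and may change from line to line. Let $\mu$ be the weight
measure of the varifold, let $\vert\mu\vert$ be its mass and let
$\tilde\mu$ be its lift to $\mathbb{H}^n$. For $x\in\mathbb{H}^n$ the
Hessian of $\psi=\cosh\dist(x,\cdot)$ is $\psi$ times the metric.
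Testing stationarity with radial cut-offs of $\nabla\psi$ gives the
monotonicity formula (compare [An]): the function
\[\tau\mapsto(\sinh\tau)^{-q}\int_{B(x,\tau)}\psi\,d\tilde\mu\]
is nondecreasing. It follows that
\begin{equation}\label{mono}
\tilde\mu(B(x,\tau))\geq ce^{(q-1)\tau}\tilde\mu(B(x,1))
\quad\text{for all }x\text{ and all }\tau\geq1.
\end{equation}
Since the varifold is integral, its density is at least $1$ almost
everywhere. So we also have $\mu(B(x,1/2))\geq c$ for $\mu$-almost
every $x$.

Define $f(x)=\mu(B(x,1))$ for $x\in M'$. By Fubini's theorem,
$\int f=C\vert\mu\vert$ and
\[\Vert f\Vert^2=\int\Bigl(\int_{B(y,1)}f\Bigr)d\mu(y)\geq
c\int\mu(B(y,1/2))\,d\mu(y)\geq c\vert\mu\vert.\]
Let $f_0$ be the average of $f$ over the fibers of $M'\to N$. The unit
balls about the points of a fiber are disjoint. Hence
$f_0\leq\vert\mu\vert/D$ and
$\Vert f_0\Vert^2\leq C\vert\mu\vert^2/D$.

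Fubini's theorem and (\ref{mono}) give the pointwise estimate
$P_{\tau+1}f\geq ce^{(q-1)\tau}f$. The function $f-f_0$ is orthogonal
to all lifts from $N$, so (\ref{up}) with $\epsilon=1/16$ applies to
it. Taking the inner product with $f$ we obtain
\[ce^{(q-1)\tau}\Vert f\Vert^2\leq
Ce^{2\rho\tau}\Vert f_0\Vert^2+Ce^{(\rho+1/4)\tau}\Vert f\Vert^2.\]
As $q$ is an integer we have $q-1\geq\rho+1/2$. For a suitable $\tau$
which depends only on $n$, the last term is thus at most half of the
left hand side. Then
\[c\vert\mu\vert\leq\Vert f\Vert^2\leq C\Vert f_0\Vert^2\leq
C\vert\mu\vert^2/D,\]
and the proposition follows. {\bf q.e.d.}

\bigskip

{\it Proof of Theorem C:} We may assume that $\pi_1(M)\subset W$, and
we use the coverings of Section 2 with
\[\eta=\frac{\sqrt\epsilon}{2c_1b}.\]
Put $\tau=R/b$. A ball of radius $\tau$ in $\mathbb{H}^n$ has volume
$O(e^{2\rho\tau})$, and so Lemma 2.5 gives
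\[\E\Vert P_\tau^{\rm new}\Vert^2=O(e^{(2\rho+\sqrt\epsilon)\tau}).\]
By (\ref{low}) and Markov's inequality, the probability that there is
a new eigenvalue in $[0,\rho^2-\epsilon]$ is
$O(e^{-\sqrt\epsilon\,\tau})$. For every large $R$ choose $\xi$ such
that there is none.

As in the proof of Theorem A we obtain connected manifolds
$M_R\to N_R$ which converge to $\mathbb{H}^n$. All eigenfunctions on
$M_R$ with eigenvalue at most $\rho^2-\epsilon$ are lifted from $N_R$.
By (\ref{low}), the number of these eigenvalues is at most $\beta^2$
times the squared Hilbert-Schmidt norm of $P_1$ on $N_R$, and hence it
is $O(\vert G\vert)$. The first property now follows from
(\ref{size}), because
\[2c_0/\eta^2=C/\epsilon\quad\text{with}\quad C=8c_0c_1^2b^2.\]

Proposition 4.1 applies to the covering $M_R\to N_R$, whose degree is
at least $\vol\,M_R/(\vert G\vert\,\vol\,M)$. Using (\ref{size}) once
more we obtain the second property. {\bf q.e.d.}

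\section{References}

\begin{enumerate}
\item[{[ACKM]}] N. Agarwal, K. Chandrasekaran, A. Kolla, V. Madan,
{\it On the expansion of group-based lifts}, SIAM J. Discrete Math. 33
(2019), 1338-1373.
\item[{[A]}] I. Agol, {\it The virtual Haken conjecture}, with an
appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013),
1045-1087.
\item[{[An]}] M. Anderson, {\it Complete minimal varieties in
hyperbolic space}, Invent. Math. 69 (1982), 477-494.
\item[{[BLNH]}] A. Bandeira, K. Lucca, P. Nizi\'c-Nikolac, R. van
Handel, {\it Matrix chaos inequalities and chaos of combinatorial
type}, Proceedings of STOC 2025.
\item[{[BHW]}] N. Bergeron, F. Haglund, D. Wise, {\it Hyperplane
sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83
(2011), 431-448.
\item[{[BC]}] C. Bordenave, B. Collins, {\it Eigenvalues of random
lifts and polynomials of random permutation matrices}, Ann. of Math.
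190 (2019), 811-875.
\item[{[Br]}] R. Brooks, {\it The fundamental group and the spectrum
of the Laplacian}, Comment. Math. Helv. 56 (1981), 581-598.
\item[{[Bu]}] A. Buchholz, {\it Optimal constants in Khintchine type
inequalities for fermions, Rademachers and $q$-Gaussian operators},
Bull. Pol. Acad. Sci. Math. 53 (2005), 315-321.
\item[{[BLS]}] M. Burger, J.-S. Li, P. Sarnak, {\it Ramanujan duals
and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992), 253-257.
\item[{[CR]}] I. Chatterji, K. Ruane, {\it Some geometric groups with
rapid decay}, Geom. Funct. Anal. 15 (2005), 311-339.
\item[{[CGT]}] J. Cheeger, M. Gromov, M. Taylor, {\it Finite
propagation speed, kernel estimates for functions of the Laplace
operator, and the geometry of complete Riemannian manifolds}, J. Diff.
Geom. 17 (1982), 15-53.
\item[{[CC]}] B. Colbois, G. Courtois, {\it Convergence de
vari\'et\'es et convergence du spectre du laplacien}, Ann. Sci. \'Ec.
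Norm. Sup. 24 (1991), 507-518.
\item[{[D]}] M. Davis, {\sl The geometry and topology of Coxeter
groups}, Princeton University Press 2008.
\item[{[FH]}] K. Fissmer, U. Hamenst\"adt, {\it Spectral convergence
of manifold pairs}, arXiv:math/0209051.
\item[{[FL]}] M. Fr\k{a}czyk, B. Lowe, {\it Minimal submanifolds and
waists of locally symmetric spaces}, preprint 2024.
\item[{[GKMP]}] D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor, G.
Patchell, {\it A new source of purely finite matricial fields},
preprint 2026.
\item[{[HP]}] U. Haagerup, G. Pisier, {\it Bounded linear operators
between $C^*$-algebras}, Duke Math. J. 71 (1993), 889-925.
\item[{[H]}] S. Helgason, {\sl Groups and geometric analysis},
Academic Press 1984.
\item[{[HM]}] W. Hide, M. Magee, {\it Near optimal spectral gaps for
hyperbolic surfaces}, Ann. of Math. 198 (2023), 791-824.
\item[{[HPRT]}] W. Hide, B. Petri, A. Roig-Sanchis, J. Thomas,
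{\it Apollonian random manifolds and their bass notes},
arXiv:2512.13139.
\item[{[JMOPT]}] F. G. Jeronimo, T. Mittal, R. O'Donnell, P. Paredes,
M. Tulsiani, {\it Explicit abelian lifts and quantum LDPC codes},
Proceedings of ITCS 2022.
\item[{[LM]}] L. Louder, M. Magee, {\it Strongly convergent unitary
representations of limit groups}, with an appendix by W. Hide and M.
Magee, J. Funct. Anal. 288 (2025).
\item[{[Ma]}] M. Magee, {\it Strong convergence of unitary and
permutation representations of groups}, preprint 2025.
\item[{[MT]}] M. Magee, J. Thomas, {\it Strongly convergent unitary
representations of right-angled Artin groups}, arXiv:2308.00863.
\item[{[Mi]}] J. Millson, {\it On the first Betti number of a constant
negatively curved manifold}, Ann. of Math. 104 (1976), 235-247.
\item[{[P]}] J. Pitts, {\sl Existence and regularity of minimal
surfaces on Riemannian manifolds}, Princeton University Press 1981.
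\item[{[S]}] M. Sageev, {\it Ends of group pairs and non-positively
curved cube complexes}, Proc. London Math. Soc. 71 (1995), 585-617.
\item[{[SX]}] P. Sarnak, X. Xue, {\it Bounds for multiplicities of
automorphic representations}, Duke Math. J. 64 (1991), 207-227.
\end{enumerate}

\end{document}
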